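\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{innerintrothm}{Theorem}
\newenvironment{introthm}[1]
  {\renewcommand\theinnerintrothm{#1}\innerintrothm}
  {\endinnerintrothm}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ind}{ind}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\CC}{\mathbb{C}}
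\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\oj}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\git}{/\!/}

\title{Stacky Resolutions That Are Not Locally Quotient Stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a smooth algebraic stack with affine diagonal and trivial generic
stabilizer which has a projective good moduli space and is not a quotient stack,
even Zariski locally. It is obtained from a cubic fivefold by modifying a single
node. Among smooth stacks that differ from a quasi-projective good moduli space
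over finitely many points, the dimension is optimal: in dimension at most four
all of them are quotient stacks. For an arbitrary nodal fivefold we decide which
of the modifications at its nodes are quotient stacks.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A smooth separated Deligne--Mumford stack of finite type over $\CC$ is known to
be a quotient stack under either of two hypotheses.
Edidin--Hassett--Kresch--Vistoli proved this when the generic stabilizer is
trivial \cite[Theorem 2.18]{EHKV}. Work of Kresch--Vistoli, combined with
Gabber's theorem on the Brauer group, gives it when the coarse space is
quasi-projective; see \cite{KV} and \cite[Theorem 4.4]{Kresch}. For Artin stacks
the role of the coarse space is taken by Alper's good moduli space \cite{Alper}.
Alper--Halpern-Leistner--Heinloth showed how to construct such spaces without a
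quotient presentation \cite{AHH}, and Alper--Hall--Rydh showed that a
presentation nevertheless exists \'etale locally on the moduli space \cite{AHR}.
This leads to the following problem.

\begin{quote}
Let $\X$ be a smooth stack with affine diagonal and a quasi-projective good
moduli space. Is $\X$ a quotient stack? Is this true at least Zariski locally,
or when the generic stabilizer is trivial?
\end{quote}

By Totaro's theorem \cite{Totaro}, the problem is closely tied to the resolution
property. Few stacks are known not to be quotients. Alper--Halpern-Leistner list
four kinds of examples in \cite[\S 2.1]{AH}; three of them are singular, and the
fourth does not have affine diagonal. In the positive direction, Edidin--Rydh
removed the infinite stabilizers of a smooth stack with a properly stable good
moduli space by a canonical birational modification \cite{ER}.

We show that all three questions have a negative answer, and that this already
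happens for stacks of a very restricted type. A \emph{punctual stacky
resolution} of a quasi-projective variety $X$ of positive dimension is a
morphism $\pi\colon\X\to X$ such that
\begin{enumerate}
\item $\X$ is a smooth irreducible algebraic stack with affine diagonal,
\item $\pi$ is a good moduli space, and
\item $\pi$ is an isomorphism over the complement of a finite set.
\end{enumerate}
Our first theorem is the counterexample.

\begin{introthm}{\ref{thm:main}}
The cubic fivefold
\[
X=\{x_0(x_1^2+\dots+x_6^2)+x_1^3+\dots+x_6^3=0\}\subset\PP^6
\]
has a punctual stacky resolution $\pi\colon\X\to X$ which is an isomorphism away
from the unique singular point $p$, and whose closed point $x$ over $p$ has
stabilizer $\SL_2$. For every open $X'\subseteq X$, every vector bundle on
$\pi^{-1}(X')$ is the pullback of a vector bundle on $X'$. No open substack of
$\X$ containing $x$ is a quotient stack or has the resolution property.
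\end{introthm}

In particular, the \'etale topology in the local structure theorem of \cite{AHR}
cannot be replaced by the Zariski topology, even for smooth stacks and even if
one allows arbitrary quotient stacks as charts. The second theorem says that
there is no punctual example of smaller dimension. It makes no assumption on the
stabilizers.

\begin{introthm}{\ref{thm:four}}
Every punctual stacky resolution $\X\to X$ with $\dim X\le 4$ has the resolution
property, and $\X\simeq[Z/\GL_r]$ for a scheme $Z$ which is affine over $X$.
\end{introthm}

The example rests on the fact that a five-dimensional node is the quotient of
the space of $2\times4$ matrices by $\SL_2$ in two ways, one for each family of
planes on the quadric $\mathrm{Gr}(2,4)$. If $X$ is a nodal fivefold, a choice
$\rho$ of one family at every node therefore gives a punctual stacky resolution,
which we say has \emph{type} $\rho$. The same choice lets us attach to a
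coherent sheaf $\cF$ on $X$ and a node $p$ a number $\ind_p(\cF)$, which compares
the degrees of $\ch_2(\cF)$ on the two families (Definition \ref{df:index}).

\begin{introthm}{\ref{thm:nodal}}
Let $X$ be a nodal fivefold and let $\X\to X$ be a stacky resolution of type
$\rho$. Then $\X$ is a quotient stack if and only if there is a coherent sheaf
$\cF$ on $X$ with $\ind_p(\cF)>0$ at every node $p$.
\end{introthm}

This is parallel to the projectivity of small resolutions of nodal threefolds,
studied by Clemens and Werner \cite{Clemens,Werner}, with cycles of codimension
two in place of Weil divisors. The two presentations of the node are an instance
of the Grassmannian duality familiar from gauge theory \cite{HT}. The failure of
spinor modules at a node to extend globally has been used as an obstruction to
semiorthogonal decompositions by Kalck--Pavic--Shinder and Kuznetsov--Shinder
\cite{KPS,KS}. Our argument needs a stabilizer of positive dimension, and it
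says nothing about the corresponding question for separated Deligne--Mumford
stacks \cite[Question 2.1]{AH}.

\subsection*{Organization}
Section \ref{sec:local} describes a punctual stacky resolution and its vector
bundles near a closed point. Section \ref{sec:extension} shows that the problem
of extending a vector bundle from a punctured henselian neighborhood to a whole
variety depends only on its class in $K$-theory. Section \ref{sec:criterion}
turns this into a criterion for being a quotient stack and proves Theorem
\ref{thm:four}. Section \ref{sec:nodal} treats nodal fivefolds in general, and
Section \ref{sec:hyp} treats hypersurfaces. The proof of Theorem \ref{thm:main}
does not use Sections \ref{sec:extension} and \ref{sec:criterion}.

\subsection*{Notation and conventions}
We work over $\CC$. Algebraic stacks are of finite type, varieties are
irreducible, and reductive groups need not be connected. A \emph{quotient stack}
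is a stack $[Z/H]$ with $Z$ an algebraic space and $H$ a linear algebraic group.
A stack has the \emph{resolution property} if every coherent sheaf is a quotient
of a vector bundle. Chow groups, singular homology and singular cohomology have
rational coefficients, while $K_0$ is the integral Grothendieck group of vector
bundles.

\section{Punctual stacky resolutions}\label{sec:local}

Let $\pi\colon\X\to X$ be a punctual stacky resolution. We fix a finite set
$S\subset X$ such that $\pi$ is an isomorphism over $X^\circ=X\setminus S$, and
we regard $X^\circ$ as an open substack of $\X$. The variety $X$ is normal and
$X^\circ$ is smooth. For $p\in S$ the fiber of $\pi$ has a unique closed point
$x_p$, and its stabilizer $G_p$ is reductive \cite{Alper}.

\begin{df}\label{df:chart}
A \emph{chart} at $p\in S$ consists of a representation $W$ of $G=G_p$, with
quotient $C=W\git G$, a pointed affine variety $(U,u)$, \'etale morphisms
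\[
(X,p)\longleftarrow(U,u)\longrightarrow(C,0)\,,
\]
and an isomorphism $\X_U:=\X\times_XU\simeq[W/G]\times_CU$ over $U$. We require
$u$ to be the only point over $S$ and the only point over $0$. We put
$U^\circ=U\setminus\{u\}$ and $C^\circ=C\setminus\{0\}$.
\end{df}

Charts exist by the slice theorem and Luna's fundamental lemma for stacks
\cite[Theorems 1.2 and 4.12]{AHR}. A smaller affine \'etale neighborhood of $u$,
with one point over $u$, is again a chart.

\begin{rk}\label{rk:cone}
The morphism $[W/G]\to C$ is an isomorphism over $C^\circ$. Indeed, the locus
over which it is an isomorphism contains a punctured neighborhood of $0$ and is
stable under the scaling action of $\Gm$. A representation $M$ of $G$ therefore
gives vector bundles on $[W/G]$, $C^\circ$, $\X_U$ and $U^\circ$. We denote all
of them by $\underline{M}$.
\end{rk}

The next two lemmas are standard; compare \cite[Theorem 10.3]{Alper} and
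\cite{EHKV}.

\begin{lem}\label{lem:local}
Let $V$ be a vector bundle on $\X$ and let $M$ be its fiber at $x_p$, viewed as
a representation of $G_p$. After replacing $U$ by a Zariski neighborhood of $u$,
we have $V|_{\X_U}\cong\underline{M}$.
\end{lem}

\begin{proof}
Write $\X_U=[\Spec A/G]$, so that $U=\Spec A^G$, and let $w$ be the fixed point
$(0,u)$. The bundle $V$ corresponds to an equivariant projective $A$-module $P$.
Since $G$ is reductive, the surjection $P\to M$ has an equivariant section. The
resulting map $A\otimes M\to P$ is an isomorphism outside a closed invariant
subset which does not contain $w$. There is an invariant function which vanishes
on this subset and not at $w$, and we invert it.
\end{proof}

\begin{lem}\label{lem:faithful}
If $\X$ is a quotient stack or has the resolution property, then there is a
vector bundle on $\X$ whose fiber at $x_p$ is a faithful representation for
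every $p\in S$.
\end{lem}

\begin{proof}
If $\X=[Z/H]$, take the bundle associated to a faithful representation of $H$.
If $\X$ has the resolution property, choose a faithful representation of each
$G_p$, push it forward along the closed immersion $BG_p\to\X$, and take a vector
bundle surjecting onto the direct sum of these sheaves.
\end{proof}

\section{Extending vector bundles}\label{sec:extension}

In this section $X$ is a normal quasi-projective variety of dimension $n\ge1$,
and $S$ is a finite set of closed points such that $X^\circ=X\setminus S$ is
smooth. Let
\[
R=\prod_{p\in S}\oj_{X,p}^h\,,\qquad Y=\Spec R\setminus S\,,
\]
and let $\m$ be the Jacobson radical of $R$. There is a flat morphism
$Y\to X^\circ$. The rank of a vector bundle on $Y$ may vary from one component
to another, and we call the bundle \emph{free} if it is trivial on each
component.

\begin{df}
A vector bundle $E$ on $Y$ is \emph{global} if $E\oplus F\cong\cE|_Y$ for some
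free bundle $F$ on $Y$ and some vector bundle $\cE$ on $X^\circ$.
\end{df}

Free bundles are global, and so are duals and direct sums of global bundles. Our
aim is the following statement.

\begin{prop}\label{prop:global}
A vector bundle on $Y$ is global if and only if its class lies in the subgroup
of $K_0(Y)$ generated by the free bundles and the image of $K_0(X^\circ)$.
\end{prop}

The proof combines approximation, in the manner of Elkik \cite{Elkik}, with
Thomason's argument for dense subcategories \cite{Thomason}. If $n=1$, then
every bundle on $Y$ is free. We assume from now on that $n\ge2$.

\begin{lem}\label{lem:approx}
Let $\cA$ and $\cB$ be vector bundles on $X^\circ$. There is a line bundle $L$
on $X$, with a trivialization over $\Spec R$, such that:
\begin{enumerate}
\item $\Hom_Y(\cA,\cB)$ is a finite $R$-module, and for every $N$ each of its
elements is congruent modulo $\m^N$ to the restriction of a morphism
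$\cA\to\cB\otimes L^k$, for some $k$;
\item each element of $\Ext^1_Y(\cA,\cB)$ is the restriction of an element of
$\Ext^1_{X^\circ}(\cA,\cB\otimes L^k)$, for some $k$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose an ample line bundle $L$ and a section $s$ whose non-vanishing locus
$X_s=\Spec A$ is affine and contains $S$. Let $I\subset A$ be the ideal of $S$,
and put $\cE=\cA^\vee\otimes\cB$. Then
\[
H^i(X_s\setminus S,\cE)=\varinjlim_k H^i(X^\circ,\cE\otimes L^k)\,,\qquad
H^i(Y,\cE)=H^i(X_s\setminus S,\cE)\otimes_AR\,.
\]
The module $H^0(X_s\setminus S,\cE)$ is finite, because $A$ is normal and $S$
has codimension at least two. Every element of $H^1(X_s\setminus S,\cE)$ is
killed by a power of $I$. Both assertions now follow from $A/I^N=R/\m^N$.
\end{proof}

\begin{lem}\label{lem:three}
Let $0\to A\to B\to D\to0$ be an exact sequence of vector bundles on $Y$. If two
of them are global, then so is the third.
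\end{lem}

\begin{proof}
We may add a free summand to both $A$ and $B$, or to both $B$ and $D$, without
changing the hypothesis or the conclusion.

Suppose that $A$ and $D$ are global. We may assume that $A=\cA|_Y$ and
$D=\cD|_Y$. By Lemma \ref{lem:approx}(2), the bundle $B$ is the restriction of
an extension of $\cD$ by $\cA\otimes L^k$.

Suppose that $B$ and $D$ are global. Adjusting first $D$ and then $B$, we may
assume that $D=\cD|_Y$ and $B=\cB|_Y$. Let $f\colon B\to D$ be the given
surjection. For $E=B$ and for $E=\oj_Y$, the cokernel of
$\Hom(E,B)\to\Hom(E,D)$ is a finite $R$-module supported on $S$. Hence there is
an $N$ such that
\begin{equation}\label{eq:factor}
\m^N\Hom(E,D)\subseteq f\circ\m\Hom(E,B)\qquad\text{for }E=B,\ \oj_Y\,.
\end{equation}
By Lemma \ref{lem:approx}(1) there is $f'\colon\cB\otimes L^{-k}\to\cD$ whose
restriction is congruent to $f$ modulo $\m^N$. Let $j\colon X^\circ\to X$ be the
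inclusion and let $\mathcal I$ be the ideal sheaf of $S$. Choose a surjection
from a vector bundle $\cP$ on $X$ onto the coherent sheaf
$\mathcal I^Nj_*\cD$. It restricts to a surjection $g\colon\cP\to\cD$ on
$X^\circ$. Thus the kernel of
\[
(f',g)\colon(\cB\otimes L^{-k})\oplus\cP\longrightarrow\cD
\]
is a vector bundle on $X^\circ$. The bundle $\cP|_Y$ is free, so
\eqref{eq:factor} gives $f'|_Y=f\circ(1+h)$ and $g|_Y=f\circ h'$ with
$h\in\m\Hom(B,B)$. By Nakayama's lemma $1+h$ is invertible, and
\[
(f',g)|_Y=(f,0)\circ\begin{pmatrix}1+h&h'\\0&1\end{pmatrix}.
\]
The kernel therefore restricts to $A\oplus\cP|_Y$, and $A$ is global.

The remaining case follows from this one by dualizing.
\end{proof}

\begin{lem}\label{lem:summand}
Every vector bundle $E$ on $Y$ is a direct summand of a global bundle.
\end{lem}

\begin{proof}
We may assume that $E$ is zero outside the component belonging to one point $p$.
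Extend $E$ to a finite $\oj_{X,p}^h$-module $M$. It comes from a coherent sheaf
on an affine \'etale neighborhood $U$ of $p$. By Zariski's main theorem, $U$ is
open in a scheme $\overline U$ which is finite over $X$. Extend the sheaf to
$\overline U$ and let $\cF$ be its pushforward to $X$. Since
$\Spec\oj_{X,p}^h$ is a connected component of $\overline U\times_X\Spec R$, the
module $M$ is a direct summand of $\cF\otimes R$.

Let $\cG$ be the $n$th syzygy in a resolution of $\cF$ by vector bundles. It is
locally free on $X^\circ$. Let $E_i$ be the restriction to $Y$ of the $i$th
syzygy of $M$, so that $E_0=E$ and we have exact sequences of vector bundles
\[
0\to E_{i+1}\to F_i\to E_i\to0
\]
with $F_i$ free. By Schanuel's lemma, $E_n$ is a direct summand of the sum of
$\cG|_Y$ and a free bundle. Now suppose that $E_{i+1}\oplus E'$ is global. As
$Y$ is quasi-affine, $E'$ is a subbundle of a free bundle $F'$, and
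$E_i\oplus(F'/E')$ is global by Lemma \ref{lem:three}. Descending induction on
$i$ gives the result.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:global}]
The condition is clearly necessary. Declare $E$ and $E'$ equivalent if
$E\oplus E_1\cong E'\oplus E_2$ for some global bundles $E_1$ and $E_2$. By
Lemma \ref{lem:summand}, the equivalence classes form a group $\Gamma$ under
direct sum. By Lemma \ref{lem:three}, the class of $E$ is zero exactly when $E$
is global.

Given an exact sequence $0\to A\to B\to D\to0$, choose $A'$ and $D'$ such that
$A\oplus A'$ and $D\oplus D'$ are global. Then $B\oplus A'\oplus D'$ is global
by Lemma \ref{lem:three}, so $B=A+D$ in $\Gamma$. We obtain a homomorphism
$K_0(Y)\to\Gamma$, and it kills the free bundles and the image of
$K_0(X^\circ)$.
\end{proof}

\section{Stacky resolutions as quotient stacks}\label{sec:criterion}

We return to a punctual stacky resolution $\X\to X$ and fix a chart at each
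$p\in S$. A family $M=(M_p)_{p\in S}$ of representations of the groups $G_p$
then defines a vector bundle $\underline{M}$ on the scheme $Y$ of Section
\ref{sec:extension}.

\begin{thm}\label{thm:criterion}
The following conditions are equivalent:
\begin{enumerate}
\item $\X$ is a quotient stack;
\item $\X$ has the resolution property;
\item $\X\simeq[Z/\GL_r]$ over $X$, for a scheme $Z$ which is affine over $X$;
\item there are faithful representations $M_p$ of $G_p$ such that the class of
$\underline{M}$ lies in the subgroup of $K_0(Y)$ generated by the free bundles
and the image of $K_0(X^\circ)$.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (3) implies (1). It also implies (2). Indeed, the morphism
$f\colon\X\to X\times B\GL_r$ is affine, so $f^*f_*\cF\to\cF$ is surjective for
every coherent sheaf $\cF$. Moreover, $f_*\cF$ is the union of its coherent
subsheaves, and $X\times B\GL_r$ has the resolution property.

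If (1) or (2) holds, take $V$ as in Lemma \ref{lem:faithful} and let $M_p$ be
its fiber at $x_p$. By Lemma \ref{lem:local}, the bundle $V|_{X^\circ}$
restricts to $\underline{M}$. This gives (4).

Assume (4). By Proposition \ref{prop:global}, after adding trivial
representations to the $M_p$ there is a vector bundle $\cE$ on $X^\circ$ with
$\cE|_Y\cong\underline{M}$. Passing to smaller charts $U_p$, we may spread this
out to isomorphisms
\[
\cE|_{U_p^\circ}\cong\underline{M_p}\,.
\]
Consider the \'etale cover of $\X$ by $X^\circ$ and the stacks $\X_{U_p}$. The
scheme $U_p\times_XU_p$ is the disjoint union of the diagonal and a scheme lying
over $X^\circ$. All the other overlaps lie over $X^\circ$. We define a descent
datum on the bundles $\cE$ and $\underline{M_p}$ by taking the identity on the
diagonals, and the isomorphisms induced by $\cE$ elsewhere. Over $X^\circ$ this
is the canonical descent datum of $\cE$. The cocycle condition thus holds on a
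dense open substack of each triple overlap, and hence everywhere. We obtain a
vector bundle $V$ on $\X$, say of rank $r$.

Let $Z$ be the frame bundle of $V$, so that $\X\simeq[Z/\GL_r]$. It is affine
over $X^\circ$. If $\X_{U_p}=[\Spec A/G_p]$, then
\[
Z\times_XU_p=[(\Spec A\times\GL_r)/G_p]\,,
\]
where $G_p$ is embedded in $\GL_r$ by means of $M_p$. This is affine over
$\GL_r/G_p$, which is affine because $G_p$ is reductive. By \'etale descent $Z$
is affine over $X$, which proves (3).
\end{proof}

\subsection*{Dimension at most four}
In low dimension condition (4) can be arranged for purely local reasons.

\begin{lem}\label{lem:chow}
Let $C=W\git G$ be as in Definition \ref{df:chart}, and let $n=\dim C$. Then
$\CH^i(C^\circ)=0$ whenever $2i\ge n$.
\end{lem}

\begin{proof}
Put $H=G\times\Gm$ and $\mathscr B=[C^\circ/\Gm]$. This is a smooth proper
Deligne--Mumford stack of dimension $n-1$, with coarse space $\Proj\CC[W]^G$.
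By Remark \ref{rk:cone} it is open in $[W/H]$. We use the Chow rings of quotient
stacks from \cite{EG}. Since $C^\circ\to\mathscr B$ is a $\Gm$-torsor, we have
\[
\CH^i(C^\circ)=\CH^i(\mathscr B)/\,h\cdot\CH^{i-1}(\mathscr B)\,,
\]
where $h$ is an ample class on the coarse space.

We claim that the cycle map $\CH^*(\mathscr B)\to H^*(\mathscr B)$ is bijective,
and prove it by the diagonal argument of Ellingsrud--Str{\o}mme \cite{ES}. The
ring $\CH^*(BH)$ is the ring of invariants of the normalizer of a maximal torus
in the symmetric algebra on its characters. Hence
$\CH^*(BH\times BH)=\CH^*(BH)\otimes\CH^*(BH)$. This ring surjects onto
$\CH^*(\mathscr B\times\mathscr B)$, because $\mathscr B\times\mathscr B$ is
open in a vector bundle over $BH\times BH$. The class of the diagonal can
therefore be written as $\sum_ka_k\times b_k$ with
$a_k,b_k\in\CH^*(\mathscr B)$. It acts as the identity correspondence, so
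\[
\alpha=\sum_k\deg(\alpha\cdot a_k)\,b_k
\]
for every $\alpha$ in $\CH^*(\mathscr B)$ or in $H^*(\mathscr B)$. The formula
in Chow groups gives injectivity, and the formula in cohomology gives
surjectivity.

The hard Lefschetz theorem holds for projective varieties with finite quotient
singularities \cite[\S1]{Steenbrink}. It shows that
$h\colon H^{2i-2}(\mathscr B)\to H^{2i}(\mathscr B)$ is surjective when
$2i-1\ge n-1$.
\end{proof}

\begin{thm}\label{thm:four}
Every punctual stacky resolution $\X\to X$ with $\dim X\le 4$ has the resolution
property, and $\X\simeq[Z/\GL_r]$ for a scheme $Z$ which is affine over $X$.
\end{thm}

\begin{proof}
Fix $p\in S$, let $N$ be a faithful representation of $G_p$, and put
$M=N\oplus N^\vee$. On $C^\circ$ we have $\ch_1(\underline{M})=0$ by
construction, and $\ch_i(\underline{M})=0$ for $i\ge2$ by Lemma \ref{lem:chow}.
The Chern character $K_0(C^\circ)\otimes\QQ\to\CH^*(C^\circ)$ is an isomorphism,
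since $C^\circ$ is smooth and quasi-projective \cite[Example 15.2.16]{Fulton}.
Hence $[\underline{M}]-\dim M$ is a torsion element of $K_0(C^\circ)$. For some
$k\ge1$, the faithful representation $M_p=M^{\oplus k}$ therefore has the class
of a trivial bundle. Now apply Theorem \ref{thm:criterion}.
\end{proof}

\section{Nodal fivefolds}\label{sec:nodal}

From now on $G=\SL_2$ acts by left multiplication on the space $W$ of $2\times4$
matrices. The invariants are generated by the $2\times2$ minors, so
$C=W\git G\subset\mathbb A^6$ is the cone over the Pl\"ucker quadric
$Q=\mathrm{Gr}(2,4)$. The matrices of rank two form a $G$-torsor over $C^\circ$.
Let $q\colon C^\circ\to Q$ be the projection, which sends a matrix to its row
space, and let
\begin{equation}\label{eq:taut}
0\to\cS\to\oj_Q^{\oplus4}\to\cS'\to0
\end{equation}
be the tautological sequence. The rows of a matrix of rank two are a basis of
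its row space, and the standard representation $\CC^2$ is self-dual. Hence
\[
\underline{\Sym^k\CC^2}\cong q^*\Sym^k\cS\qquad\text{on }C^\circ\,.
\]

A \emph{ruling} of a smooth quadric fourfold is one of its two families of
planes. On $Q$, the \emph{standard} ruling consists of the planes $\Pi$ of
subspaces contained in a fixed hyperplane. The other ruling consists of the
planes $\Pi'$ of subspaces containing a fixed line. We have
$\cS|_\Pi\cong\Omega^1_{\PP^2}(1)$ and $\cS|_{\Pi'}\cong\oj\oplus\oj(-1)$, and
therefore
\begin{equation}\label{eq:degrees}
\int_\Pi c_1(\cS)^2=\int_{\Pi'}c_1(\cS)^2=1\,,\qquad
\int_\Pi c_2(\cS)=1\,,\qquad\int_{\Pi'}c_2(\cS)=0\,.
\end{equation}

\subsection*{The stack associated to a choice of rulings}

\begin{df}
A \emph{nodal fivefold} is a quasi-projective variety $X$ of dimension five
whose completed local ring at every singular point is isomorphic to
$\widehat\oj_{C,0}$. We take $S$ to be the set of nodes. We write
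$\widetilde X\to X$ for the blow-up of $S$, and $Q_p$ for the exceptional
quadric over $p$.

Let $\rho=(\rho_p)_{p\in S}$ be a choice of a ruling of each $Q_p$. A
\emph{stacky resolution of type $\rho$} is a punctual stacky resolution of $X$
which is an isomorphism over $X^\circ$ and has, at each $p\in S$, a chart with
the above $G$ and $W$ that carries $\rho_p$ to the standard ruling.
\end{df}

\begin{prop}\label{prop:exist}
A nodal fivefold has a stacky resolution of type $\rho$ for every $\rho$.
\end{prop}

\begin{proof}
By Artin approximation \cite[Corollary 2.6]{Artin} there are \'etale morphisms
$(X,p)\leftarrow(U_p,u_p)\to(C,0)$, where $U_p$ is an affine variety whose only
singular point is $u_p$. An orthogonal reflection of $\mathbb A^6$ preserves $C$
and exchanges the rulings. We may thus assume that $\rho_p$ corresponds to the
standard ruling. For a scheme $T$ over $X$, put
\[
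\X(T)=\prod_{p\in S}\Hom_C\bigl(T\times_XU_p,[W/G]\bigr)\,.
\]
This defines a stack over $X$.

If the image of $T$ does not contain $p$, then $T\times_XU_p$ maps to $C^\circ$,
and the factor indexed by $p$ is a point. In particular $\X\to X$ is an
isomorphism over $X^\circ$. If $T$ is a scheme over $U_p$, then the factors
indexed by the other nodes are points. Moreover, $T\times_XU_p$ is the disjoint
union of the graph of $T\to U_p$ and a scheme which maps to $C^\circ$, because
$(u_p,u_p)$ is the only point of $U_p\times_XU_p$ over $p$. It follows that
\[
\X\times_XU_p\simeq[W/G]\times_CU_p\,.
\]

The schemes $X^\circ$ and $W\times_CU_p$ therefore form a representable smooth
cover of $\X$. So $\X$ is a smooth algebraic stack, in which $X^\circ$ is dense.
Having affine diagonal over $X$, and having $X$ as good moduli space, are
\'etale local conditions on $X$ \cite[Proposition 4.7]{Alper}. They hold for
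$[W/G]\to C$, and hence for $\X\to X$. Since $X$ is separated, $\X$ has affine
diagonal.
\end{proof}

\subsection*{The index at a node}
Fix $\rho$. For $\alpha\in H^4(\widetilde X)$ we put
\[
\langle\alpha\rangle_p=\int_{\Pi'}\alpha-\int_{\Pi}\alpha\,,
\]
where $\Pi\subset Q_p$ is a plane in $\rho_p$ and $\Pi'\subset Q_p$ is a plane
in the other ruling.

\begin{lem}\label{lem:bracket}
The number $\langle\alpha\rangle_p$ depends only on the restriction of $\alpha$
to $X^\circ$.
\end{lem}

\begin{proof}
By the Gysin sequence, the kernel of $H^4(\widetilde X)\to H^4(X^\circ)$ is
spanned by the pushforwards of the hyperplane classes of the exceptional
quadrics. Let $h$ be the hyperplane class of $Q_p$. The normal bundle of $Q_p$
is $\oj(-1)$, so the pushforward of $h$ restricts to $-h^2$ on $Q_p$, and to
zero on the other quadrics. The class $h^2$ has degree one on every plane.
\end{proof}

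\begin{df}\label{df:index}
Let $\cF$ be a coherent sheaf on $X^\circ$, and let $\widetilde\cF$ be any
coherent extension of it to $\widetilde X$. The \emph{index} of $\cF$ at $p$ is
\[
\ind_p(\cF)=\langle\ch_2(\widetilde\cF)\rangle_p\,.
\]
The index of a coherent sheaf on $X$ or on $\X$ is the index of its restriction
to $X^\circ$.
\end{df}

\begin{rk}\label{rk:index}
By Lemma \ref{lem:bracket}, the index is independent of $\widetilde\cF$ and
additive in exact sequences. It is unchanged by pullback to an \'etale
neighborhood of $p$, since blowing up and the Chern character commute with
\'etale base change. In particular, it vanishes for a sheaf on $X$ which is
locally free at $p$. Replacing $\rho_p$ by the other ruling changes its sign.
\end{rk}

The source of the obstruction is that representations never have negative index.

\begin{prop}\label{prop:positive}
Let $\X\to X$ be a stacky resolution of type $\rho$. Let $V$ be a vector bundle
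on $\X$ whose fiber at $x_p$ is $\bigoplus_{k\ge0}(\Sym^k\CC^2)^{\oplus m_k}$.
Then
\[
\ind_p(V)=\sum_{k\ge1}m_k\binom{k+2}{3}\,.
\]
Thus $\ind_p(V)\ge0$, with equality if and only if $G_p$ acts trivially on the
fiber.
\end{prop}

\begin{proof}
By Lemma \ref{lem:local} and Remark \ref{rk:index}, it is enough to compute the
index of $q^*\Sym^k\cS$ at the vertex of $C$. The blow-up $\widetilde C$ is the
total space of a line bundle on $Q$, and we use the pullback of $\Sym^k\cS$ as
the extension. If $\xi$ and $\eta$ are the Chern roots of $\cS$, then
\[
\ch_2(\Sym^k\cS)=\frac12\sum_{i=0}^k\bigl(i\xi+(k-i)\eta\bigr)^2
=\frac{k(k+1)(2k+1)}{12}\,c_1(\cS)^2-\binom{k+2}{3}c_2(\cS)\,.
\]
By \eqref{eq:degrees}, the index is $\binom{k+2}{3}$.
\end{proof}

\begin{rk}
For a smooth Deligne--Mumford stack with trivial generic stabilizer, the tangent
bundle is a faithful vector bundle. Here the tangent complex at $x_p$ has class
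$W-\mathfrak{sl}_2=4\,\CC^2-\Sym^2\CC^2$, and its index is $4\cdot1-4=0$. This
is forced by symmetry, since the tangent bundle of $X^\circ$ does not depend on
the ruling.
\end{rk}

\begin{thm}\label{thm:nodal}
Let $X$ be a nodal fivefold and let $\X\to X$ be a stacky resolution of type
$\rho$. Then $\X$ is a quotient stack if and only if there is a coherent sheaf
$\cF$ on $X$ with $\ind_p(\cF)>0$ at every node $p$.
\end{thm}

\begin{proof}
If $\X$ is a quotient stack, take $V$ as in Lemma \ref{lem:faithful} and extend
$V|_{X^\circ}$ to a coherent sheaf on $X$. Its indices are positive by
Proposition \ref{prop:positive}.

Conversely, let $\cG$ be the sixth syzygy in a resolution of $\cF$ by vector
bundles on $X$. It is locally free on $X^\circ$, it is maximal Cohen--Macaulay
at the nodes, and it has the same indices as $\cF$. By \cite{Knorrer,BEH}, every
maximal Cohen--Macaulay module over $\widehat\oj_{C,0}$ is a direct sum of a
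free module and copies of the completions of the two spinor modules
$\Gamma(C^\circ,q^*\cS)$ and $\Gamma(C^\circ,q^*\cS')$. Finite modules over a
Noetherian local ring are isomorphic as soon as their completions are. After
shrinking the chart at $p$, we therefore have
\[
\cG|_{U_p^\circ}\cong(q^*\cS)^{\oplus a_p}\oplus(q^*\cS')^{\oplus b_p}
\oplus\oj^{\oplus c_p}\,.
\]
By \eqref{eq:taut}, the class of this bundle is $(a_p-b_p)[q^*\cS]$ plus a
multiple of $[\oj]$, and $a_p-b_p=\ind_p(\cG)>0$. The faithful representations
$M_p=(\CC^2)^{\oplus(a_p-b_p)}$ thus satisfy condition (4) of Theorem
\ref{thm:criterion}.
\end{proof}

\section{Hypersurfaces}\label{sec:hyp}

\begin{thm}\label{thm:main}
The cubic fivefold
\[
X=\{x_0(x_1^2+\dots+x_6^2)+x_1^3+\dots+x_6^3=0\}\subset\PP^6
\]
has a punctual stacky resolution $\pi\colon\X\to X$ which is an isomorphism away
from the unique singular point $p$, and whose closed point $x$ over $p$ has
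stabilizer $\SL_2$. For every open $X'\subseteq X$, every vector bundle on
$\pi^{-1}(X')$ is the pullback of a vector bundle on $X'$. No open substack of
$\X$ containing $x$ is a quotient stack or has the resolution property.
\end{thm}

\begin{proof}
Write the equation as $x_0f_2+f_3$, and let $T=\{f_2=f_3=0\}\subset\PP^5$. If
the gradients of $f_2$ and $f_3$ are proportional at a point of $\PP^5$, then
all its nonzero coordinates are equal, and so $f_2\ne0$ there. Hence $T$ is a
smooth threefold. At a singular point of $X$ we have $f_2=f_3=0$ and
$x_0\nabla f_2+\nabla f_3=0$. It follows that $p=[1:0:\dots:0]$ is the only
singular point, and it is a node because $f_2$ is nondegenerate. Let $\X$ be
given by Proposition \ref{prop:exist}, for either ruling.

We first show that $\ind_p$ vanishes identically. The blow-up of $\PP^6$ at $p$
is a $\PP^1$-bundle over $\PP^5$. In fiber coordinates $[x_0:t]$, the variety
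$\widetilde X$ is defined by $x_0f_2+tf_3=0$. Thus $\widetilde X$ is the blow-up
of $\PP^5$ along $T$, and
\[
H^4(\widetilde X)\cong H^4(\PP^5)\oplus H^2(T)
\]
has dimension two by the Lefschetz hyperplane theorem. Let $\ell$ be the
pullback to $\widetilde X$ of the hyperplane class of $\PP^6$, and let $\gamma$
be the pushforward of the hyperplane class of $Q_p$. The class $\ell^2$ is
nonzero and vanishes on $Q_p$, whereas $\gamma$ does not vanish on $Q_p$. So
$\ell^2$ and $\gamma$ form a basis. We have $\langle\ell^2\rangle_p=0$, and
$\langle\gamma\rangle_p=0$ by Lemma \ref{lem:bracket}. Hence every coherent
sheaf on $X$ has index zero.

Now let $V$ be a vector bundle on $\pi^{-1}(X')$. We may assume that $p\in X'$.
The restriction of $V$ to $X'\setminus\{p\}$ extends to a coherent sheaf on $X$,
so $\ind_p(V)=0$. By Proposition \ref{prop:positive}, applied to $X'$, the group
$\SL_2$ acts trivially on the fiber at $x$. By Lemma \ref{lem:local}, the bundle
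$V$ is trivial over an \'etale neighborhood of $p$. It follows that $\pi_*V$ is
locally free and that $\pi^*\pi_*V\to V$ is an isomorphism. By Lemma
\ref{lem:faithful}, $\pi^{-1}(X')$ is not a quotient stack and does not have the
resolution property.

Finally, every point of the fiber over $p$ specializes to $x$, and $\pi$ is
closed. An open substack containing $x$ therefore contains $\pi^{-1}(X')$ for
some neighborhood $X'$ of $p$. Both properties are inherited by open substacks,
which proves the last assertion.
\end{proof}

Taking $X'$ affine gives a smooth stack with affine diagonal and affine good
moduli space which is not of the form $[\Spec A/\GL_r]$. Taking products with
projective spaces gives smooth stacks of every dimension at least five which are
birational to a projective good moduli space and are not Zariski locally
quotient stacks. The shortage of vector bundles is also visible in $K$-theory.

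\begin{cor}
For the stack $\X$ of Theorem \ref{thm:main}, the map from $K_0(\X)$ to the
Grothendieck group of coherent sheaves has a cokernel of infinite rank.
\end{cor}

\begin{proof}
Take derived fibers at $x$, with values in the representation ring $\ZZ[\chi]$
of $\SL_2$, where $\chi=[\CC^2]$. Vector bundles give only integers. By the
Koszul complex, the pushforward of a representation $M$ along $B\SL_2\to\X$
gives $(2-\chi)^4[M]$.
\end{proof}

\subsection*{The role of the defect}
Let $X\subset\PP^6$ be a nodal hypersurface of degree $d\ge3$. Its \emph{defect}
$\delta$ is the number of nodes minus the number of independent conditions they
impose on forms of degree $3d-7$. Dimca proved that $\dim H_6(X)=1+\delta$
\cite{Dimca}. By Poincar\'e duality on $X^\circ$ we have
$H^4(X^\circ)\cong H_6(X)$, and the square $\ell^2$ of the hyperplane class is a
nonzero element of this group.

\begin{cor}\label{cor:defect}
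Suppose that $X$ is singular and $\delta=0$. Then no stacky resolution of $X$ of
any type $\rho$ is a quotient stack, even in a Zariski neighborhood of one of
the points $x_p$. This applies whenever the number of nodes is between $1$ and
$3d-6$.
\end{cor}

\begin{proof}
The group $H^4(X^\circ)$ is spanned by $\ell^2$, so all indices vanish by Lemma
\ref{lem:bracket}. We conclude as in the proof of Theorem \ref{thm:main}. For
the last assertion, any $k+1$ or fewer points impose independent conditions on
forms of degree $k$.
\end{proof}

When the defect is positive, the answer can depend on the rulings.

\begin{ex}
Let $X=\{x_0g_0+x_1g_1+x_2g_2=0\}\subset\PP^6$, where the $g_i$ are general
forms of degree $d-1$. It contains the linear space
$P=\{x_0=x_1=x_2=0\}\cong\PP^3$. Its singular points are the $(d-1)^3$ nodes
$P\cap\{g_0=g_1=g_2=0\}$. The Koszul resolution of this complete intersection
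gives $\delta=h^3(\oj_{\PP^3}(-4))=1$.

The strict transform of $P$ meets each $Q_p$ transversally in a plane. Two
planes on a quadric fourfold have intersection number $1$ if they belong to the
same ruling, and $0$ otherwise. Hence $\ind_p(\oj_P)=\pm1$, with the sign
determined by $\rho_p$. In particular, $\ell^2$ and the class of $P$ form a
basis of $H^4(X^\circ)$. For every coherent sheaf $\cF$, the vector
$(\ind_p\cF)_{p\in S}$ is therefore a multiple of $(\ind_p\oj_P)_{p\in S}$, and
the ideal sheaf of $P$ realizes the multiple $-1$.

By Theorem \ref{thm:nodal}, exactly two of the $2^{(d-1)^3}$ types give quotient
stacks, namely those for which all the signs agree. Applying the same theorem to
open subsets containing a single node shows that every type gives a stack which
is Zariski locally a quotient stack.
\end{ex}

\begin{thebibliography}{EHKV01}

\bibitem[Alp13]{Alper}
J.~Alper, \emph{Good moduli spaces for Artin stacks}, Ann. Inst. Fourier
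\textbf{63} (2013), 2349--2402.

\bibitem[AHR20]{AHR}
J.~Alper, J.~Hall, and D.~Rydh, \emph{A Luna \'etale slice theorem for algebraic
stacks}, Ann. of Math. \textbf{191} (2020), 675--738.

\bibitem[AH26]{AH}
J.~Alper and D.~Halpern-Leistner, \emph{The intrinsic approach to moduli
theory}, arXiv:2603.21412.

\bibitem[AHH23]{AHH}
J.~Alper, D.~Halpern-Leistner, and J.~Heinloth, \emph{Existence of moduli spaces
for algebraic stacks}, Invent. Math. \textbf{234} (2023), 949--1038.

\bibitem[Art69]{Artin}
M.~Artin, \emph{Algebraic approximation of structures over complete local
rings}, Publ. Math. IH\'ES \textbf{36} (1969), 23--58.

\bibitem[BEH87]{BEH}
R.-O.~Buchweitz, D.~Eisenbud, and J.~Herzog, \emph{Cohen--Macaulay modules on
quadrics}, Lecture Notes in Math. \textbf{1273}, Springer, 1987, 58--116.

\bibitem[Cle83]{Clemens}
C.~H.~Clemens, \emph{Double solids}, Adv. Math. \textbf{47} (1983), 107--230.

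\bibitem[Dim90]{Dimca}
A.~Dimca, \emph{Betti numbers of hypersurfaces and defects of linear systems},
Duke Math. J. \textbf{60} (1990), 285--298.

\bibitem[EG98]{EG}
D.~Edidin and W.~Graham, \emph{Equivariant intersection theory}, Invent. Math.
\textbf{131} (1998), 595--634.

\bibitem[EHKV01]{EHKV}
D.~Edidin, B.~Hassett, A.~Kresch, and A.~Vistoli, \emph{Brauer groups and
quotient stacks}, Amer. J. Math. \textbf{123} (2001), 761--777.

\bibitem[ER21]{ER}
D.~Edidin and D.~Rydh, \emph{Canonical reduction of stabilizers for Artin stacks
with good moduli spaces}, Duke Math. J. \textbf{170} (2021), 827--880.

\bibitem[Elk73]{Elkik}
R.~Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau
hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. \textbf{6} (1973), 553--603.

\bibitem[ES93]{ES}
G.~Ellingsrud and S.~A.~Str{\o}mme, \emph{Towards the Chow ring of the Hilbert
scheme of $\PP^2$}, J. Reine Angew. Math. \textbf{441} (1993), 33--44.

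\bibitem[Ful98]{Fulton}
W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[HT07]{HT}
K.~Hori and D.~Tong, \emph{Aspects of non-abelian gauge dynamics in
two-dimensional $\mathcal N=(2,2)$ theories}, J. High Energy Phys. (2007),
no.~5, 079.

\bibitem[KPS21]{KPS}
M.~Kalck, N.~Pavic, and E.~Shinder, \emph{Obstructions to semiorthogonal
decompositions for singular threefolds I: K-theory}, Mosc. Math. J. \textbf{21}
(2021), 567--592.

\bibitem[Kn\"o87]{Knorrer}
H.~Kn\"orrer, \emph{Cohen--Macaulay modules on hypersurface singularities I},
Invent. Math. \textbf{88} (1987), 153--164.

\bibitem[Kre09]{Kresch}
A.~Kresch, \emph{On the geometry of Deligne--Mumford stacks}, Algebraic geometry
(Seattle 2005), Proc. Sympos. Pure Math. \textbf{80}, Part 1, Amer. Math. Soc.,
2009, 259--271.

\bibitem[KV04]{KV}
A.~Kresch and A.~Vistoli, \emph{On coverings of Deligne--Mumford stacks and
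surjectivity of the Brauer map}, Bull. London Math. Soc. \textbf{36} (2004),
188--192.

\bibitem[KS23]{KS}
A.~Kuznetsov and E.~Shinder, \emph{Categorical absorptions of singularities and
degenerations}, \'Epijournal G\'eom. Alg\'ebrique, special volume in honour of
C.~Voisin (2023).

\bibitem[Ste77]{Steenbrink}
J.~H.~M.~Steenbrink, \emph{Mixed Hodge structure on the vanishing cohomology},
Real and complex singularities (Oslo 1976), Sijthoff and Noordhoff, 1977,
525--563.

\bibitem[Tho97]{Thomason}
R.~W.~Thomason, \emph{The classification of triangulated subcategories},
Compositio Math. \textbf{105} (1997), 1--27.

\bibitem[Tot04]{Totaro}
B.~Totaro, \emph{The resolution property for schemes and stacks}, J. Reine
Angew. Math. \textbf{577} (2004), 1--22.

\bibitem[Wer87]{Werner}
J.~Werner, \emph{Kleine Aufl\"osungen spezieller dreidimensionaler
Variet\"aten}, Bonner Math. Schriften \textbf{186}, 1987.

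\end{thebibliography}

\end{document}
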